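\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\crk}{\operatorname{crk}}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\IH}{\operatorname{IH}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\form}[2]{\langle #1,#2\rangle}

\begin{document}
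\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\Large\bf Kazhdan-Lusztig positivity for matroids by deletion and contraction}\\

{\small
\begin{quote}
\noindent{\em Abstract.}
Elias, Proudfoot, and Wakefield showed that the Kazhdan-Lusztig polynomial of a representable matroid is the intersection cohomology Poincar\'e polynomial of a reciprocal plane, and hence has non-negative coefficients. We reprove this theorem without weights, purity, the hard Lefschetz theorem, or the decomposition theorem. Their place is taken by a deletion-contraction identity for quadratic forms over $\Q$. The identity does not require a representation, so we also obtain a short proof of non-negativity for all matroids that uses only linear algebra.
\end{quote}}

\section{Introduction}
The aim of this note is to give an elementary proof of the main theorem of \cite{EPW}. We first recall what it says and how it has been proved before.

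All matroids will be loopless. Let $M$ be a matroid on a finite set $\cI$, with lattice of flats $L(M)$ and characteristic polynomial $\chi_M(t)=\sum_F\mu(\emptyset,F)\,t^{\crk F}$, where $\crk F=\rk M-\rk F$. As in \cite{EPW}, we write $M_F$ and $M^F$ for the minors on $F$ and $\cI\sm F$ whose lattices of flats are $[\emptyset,F]$ and $[F,\cI]$.

\begin{theorem}\label{comb}
There is a unique family of polynomials $P_M(t)\in\Z[t]$ such that $P_M(t)=1$ when $\rk M=0$, $\deg P_M(t)<\frac12\rk M$ when $\rk M>0$, and
\begin{equation}\label{recursion}
t^{\rk M}P_M(t^{-1})=\sum_{F\in L(M)}\chi_{M_F}(t)\,P_{M^F}(t).
\end{equation}
All coefficients of these polynomials are non-negative.
\end{theorem}

An arrangement $\cA$ over $\Fq$ amounts to a linear subspace $V\subset\bA^\cI$ that lies in no coordinate hyperplane. The coordinate functions on $V$ represent a matroid $M_\cA$. The {\bf reciprocal plane} $X_\cA$ is the closure in $\bA^\cI$ of the coordinatewise inverse of $V\cap\Gm^\cI$. Fix a prime $\ell\nmid q$.

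\begin{theorem}\label{geom}
The intersection cohomology $\IH^*(X_\cA;\Ql)$ vanishes in odd degrees, Frobenius acts in degree $2k$ as the scalar $q^k$, and
$$\sum_{k\geq0}\dim\IH^{2k}(X_\cA;\Ql)\,t^k=P_{M_\cA}(t).$$
\end{theorem}

The first sentence of Theorem \ref{comb} is \cite[Theorem 2.2]{EPW}. Theorem \ref{geom} is \cite[Proposition 3.9 and Theorem 3.10]{EPW}, where it is used to prove non-negativity for representable matroids. Earlier proofs come in three kinds.

\begin{itemize}
\item {\bf Point counting:} The original argument, later axiomatized by Proudfoot \cite{KLS}, combines the Lefschetz trace formula with purity and the hard Lefschetz theorem for intersection cohomology.
\item {\bf Resolution:} Vanishing in odd degrees also follows by applying the decomposition theorem to the augmented wonderful variety; see \cite[\S1.3]{SHCG} and \cite[\S4]{BP}.
\item {\bf Arbitrary matroids:} Braden, Huh, Matherne, Proudfoot, and Wang \cite{SHCG} proved non-negativity in general, through a long induction inside the augmented Chow ring. Amini, Huh, and Larson \cite{AHL} replace much of that induction by a decomposition theorem for Lefschetz modules, which takes the Hodge theory of the Chow ring as input. Coron \cite{Coron} gave an independent proof of non-negativity by operadic methods.
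\end{itemize}

The proof below uses none of these results. We attach to $M$ a filtered vector space with a quadratic form, and everything reduces to an inequality (HR) for that form. For a suitable element $e$, the form is the sum of a form coming from the deletion of $e$ and a form coming from the contraction of $e$. A primitive vector can be adjusted so that it is primitive for both summands, and then the inequality for $M$ is the sum of two inequalities for smaller matroids.

\begin{remark}
Much of the framework is borrowed. Our ``systems'' are a filtered, self-dual version of the sheaves on $L(M)$ in \cite{BP,Parity}, and Lemma \ref{split} is an easy analogue of the decomposition of pure modules in \cite{Parity}. Condition (HR) is modeled on the Hodge-Riemann relations for $\underline{\IH}(M)$ in \cite{SHCG} and on Williamson's local Hodge theory \cite{Wil}. Pushing forward along a deletion is the idea behind the formula of Braden and Vysogorets \cite{BV}, and it is also used in \cite{SHCG}. Carrying definiteness through an induction in order to split off summands follows \cite{EW}. What we believe to be new is the argument of Subsection \ref{sec:deletion}, which proves the local inequalities on their own, with no Chow ring, no global Lefschetz operator, and no deformation argument. We do not reprove the global K\"ahler package or the top-heavy theorem of \cite{SHCG}.
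\end{remark}

Section \ref{sec:combinatorics} (Combinatorics) is self-contained and proves Theorem \ref{comb}. Section \ref{sec:geometry} (Geometry) deduces Theorem \ref{geom}, using only formal properties of intersection cohomology.

\section{Combinatorics}\label{sec:combinatorics}
This section builds a vector space for each flat and shows that these spaces have the Kazhdan-Lusztig polynomials as their Poincar\'e polynomials.

\subsection{Systems}
A {\bf quadratic space} is a finite dimensional $\Q$-vector space with a nondegenerate symmetric bilinear form. Filtrations are increasing, indexed by $\Z$, zero for $k\ll0$, and everything for $k\gg0$.

Let $U\subset L(M)$ be an upper set, and suppose that we have a quadratic space $N_F$ for each $F\in U$. For $U'\subset U$, let $N_{U'}$ be the orthogonal sum of the $N_F$ with $F\in U'$. We regard it as a subspace of $N_U$ and write $v\mapsto v_{U'}$ for the projection onto it. Suppose also that each $N_{\geq F}$ has a filtration $W^F_\bullet$. For an upper set $U'\subset U$, put
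$$W_k(U'):=\{v\in N_{U'}\mid v_{\geq F}\in W_k^F\text{ for all }F\in U'\}.$$
We call these data a {\bf system} on $U$ if, for all $F\in U$ and all $k$,
\begin{itemize}
\item[(S1)] the orthogonal complement of $W^F_k$ in $N_{\geq F}$ is $W^F_{\crk F-1-k}$;
\item[(S2)] the projection of $W^F_k$ to $N_{>F}$ is $W_k(>\!F)$.
\end{itemize}
Both axioms involve only the interval $[F,\cI]=L(M^F)$. Whenever a flat $F$ is under discussion, $n$ denotes its corank, $m$ denotes the largest integer less than $n/2$, and
$$S^F_k:=\text{the projection of $W^F_k$ to $N_F$},\qquad A_k:=W_k(>\!F),\qquad B_k:=\sum_{G>F}W^G_{k-\rk G+\rk F}.$$
The subspaces $A_k,B_k\subset N_{>F}$ are defined as soon as the system is defined on the flats above $F$. Note that $n-1-m=\lfloor n/2\rfloor$ equals $m$ or $m+1$, according as $n$ is odd or even.

\begin{lemma}\label{basic}
Every system has the following properties.
\begin{enumerate}
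\item We have $W_k(\geq\! F)=W_k^F$. For upper sets $U''\subset U'$, the projection $W_k(U')\to W_k(U'')$ is surjective. If $U'=U''\sqcup\{F\}$, its kernel is $W^F_k\cap N_F$.
\item If the system is defined above $F$, then $B_k=A_{n-1-k}^\perp$ and $B_k\subset A_k$.
\item If it is also defined at $F$, then $W^F_k\cap N_{>F}=B_k$ and $W^F_k\cap N_F=(S^F_{n-1-k})^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item 1 follows from (S2), by adding one flat at a time. The space $A_{n-1-k}$ is the intersection over $G>F$ of the preimages of $W^G_{n-1-k}$, so (S1) shows that its orthogonal complement is $B_k$. By (S1) again, the intersection of $W_k^F$ with $N_{>F}$ or $N_F$ is the orthogonal complement there of the projection of $W^F_{n-1-k}$. This gives item 3.

In particular, $W^G_j\subset W^K_{j+\rk G-\rk K}$ whenever $K\leq G$. Now let $G,K>F$ and $v\in W^G_j$, where $j=k-\rk G+\rk F$. Then
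$$v_{\geq K}=v_{\geq G\vee K}\in W^{G\vee K}_j\subset W^K_{j+\rk(G\vee K)-\rk K}\subset W^K_k,$$
where the last inclusion is semimodularity. Thus $B_k\subset A_k$.
\end{proof}

\subsection{Hodge systems}
A system is {\bf Hodge at $F$ in degree $k$} if $(-1)^{n+k}\form{\,}{}$ is positive definite on $S^F_k\cap(S^F_{k-1})^\perp$. If this holds for all $k\leq j$, then $S^F_j$ is nondegenerate, with signature
\begin{equation}\label{signature}
\sum_{k\leq j}(-1)^{n+k}\dim S^F_k/S^F_{k-1}.
\end{equation}
When no degree or no flat is named, we mean all of them. Let $T_F:=(S^F_m)^\perp\subset N_F$.

For a system defined above $F$, consider the following condition at $F$:
\begin{itemize}
\item[(HR)] If $k\leq m$ and $a\in A_k\cap A_{k-1}^\perp$, then $(-1)^{n+k-1}\form aa\geq0$, with equality only if $a\in B_k$.
\end{itemize}
For $k\leq m$, Lemma \ref{basic} gives $B_k\subset A_k\cap A_k^\perp$. Hence (HR) implies that
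\begin{equation}\label{radical}
A_k\cap A_k^\perp=B_k\qquad\text{for all }k\leq m.
\end{equation}

\begin{lemma}\label{extend}
Let $F$ be a flat.
\begin{enumerate}
\item A system on $[F,\cI]$ with $W^F_m\cap N_F=0$ is Hodge at $F$ in all degrees $k\leq m$ if and only if (HR) holds at $F$.
\item Suppose that a system on $[F,\cI]$ is Hodge at $F$. Then (HR) holds at $F$, and $T_F$ is zero for odd $n$ and definite of sign $(-1)^{n/2}$ for even $n$. The system is recovered from $T_F$ and its restriction to $(F,\cI]$ by the formulas
\begin{equation}\label{formulas}
N_F=(A_m/B_m)\oplus T_F,\qquad
W^F_k=\begin{cases}\{(\bar a,a)\mid a\in A_k\}&\text{if }k\leq m,\\ (W^F_{n-1-k})^\perp&\text{if }k>m,\end{cases}
\end{equation}
where $\bar a$ is the class of $a$ in $A_m/B_m$ and $\form{\bar a}{\bar b}=-\form ab$.
\item If a system on $(F,\cI]$ satisfies (HR) at $F$, then \eqref{formulas} with $T_F=0$ extends it to a system on $[F,\cI]$ that is Hodge at $F$.
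\end{enumerate}
\end{lemma}

\begin{proof}
1. For $k\leq m$, the projection $W^F_k\to A_k$ is bijective. Write $(\bar a,a)$ for the preimage of $a$. By Lemma \ref{basic}(3), the map $a\mapsto\bar a$ takes $A_k$ onto $S^F_k$ with kernel $B_k$. Since $W^F_m$ is isotropic by (S1), we have $\form{\bar a}{\bar b}=-\form ab$. The two conditions are therefore the same.

2. Since $S^F_m$ is nondegenerate, $N_F=S^F_m\oplus T_F$ and $W^F_m\cap N_F\subset S^F_m\cap(S^F_m)^\perp=0$. Item 1 and its proof give (HR) and \eqref{formulas}. Lemma \ref{basic}(3) gives $T_F\subset S^F_{\lfloor n/2\rfloor}$, which implies the claims about $T_F$.

3. By \eqref{radical}, the form on $N_F=A_m/B_m$ is well defined and nondegenerate. The space $W^F_m$ is isotropic. If $n$ is odd, then $B_m=A_m^\perp$, so $\dim N_{\geq F}=2\dim A_m$ and $W^F_m$ is its own orthogonal complement. Thus $W^F_\bullet$ is a filtration satisfying (S1). For $k\leq m$, (S2) is clear, and \eqref{radical} gives $W^F_k\cap N_{>F}=A_k\cap B_m=B_k$. Taking orthogonal complements, we see that $W^F_{n-1-k}$ projects onto $B_k^\perp=A_{n-1-k}$, which is (S2) in the remaining degrees. The extension is Hodge at $F$ by item 1, because $S^F_m=N_F$.
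\end{proof}

Call a Hodge system on $L(M)$ {\bf minimal} if $N_\cI=\Q$, with the form $xy$, and $T_F=0$ for all $F\neq\cI$. The heart of the paper is the following statement, which is proved in Subsection \ref{sec:deletion}.

\begin{theorem}\label{exists}
Every matroid has a minimal system.
\end{theorem}

\begin{example}\label{boolean}
Let $M$ be Boolean. Take $N_G=\Q$ with the form $(-1)^{\crk G}xy$, so that $N_{\geq F}$ is the space of functions on $[F,\cI]$. It has a basis $\{x_R\mid R\subset\cI\sm F\}$, where $x_R(G)$ is $1$ if $G\cap R=\emptyset$ and $0$ otherwise. Let $W^F_k$ be spanned by the $x_R$ with $|R|\leq k$. We have $\form{x_R}{x_{R'}}=0$ unless $R\cup R'=\cI\sm F$, so (S1) follows by counting dimensions. The restriction of $x_R$ to $[G,\cI]$ is $x_R$ if $G\cap R=\emptyset$ and zero otherwise, and the $x_R$ with $R\neq\cI\sm F$ form a basis of $N_{>F}$. This gives (S2). Since $S^F_{-1}=0$ and $S^F_0=N_F$, the system is minimal.
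\end{example}

\begin{lemma}\label{split}
Suppose that $M_G$ has a minimal system for every flat $G$ of $M$. Then every Hodge system $N$ on $L(M)\sm\{\emptyset\}$ satisfies (HR) at $\emptyset$.
\end{lemma}

\begin{proof}
Let $G\neq\emptyset$ be a flat with $T_G\neq0$, so that $\crk G=2j$ and $T_G$ is definite of sign $(-1)^j$. Take a minimal system for $M_G$, tensor it with $T_G$, put its $k^{\rm th}$ filtration steps in degree $k+j$, and extend it by zero to the flats not contained in $G$. The result is a Hodge system $N^{(G)}$ on all of $L(M)$. Its space $T_F$ equals $T_G$ for $F=G$ and vanishes for every other $F$.

The orthogonal sum $\bigoplus_GN^{(G)}$ is thus Hodge, and it has the same space $T_F$ as $N$ at each nonempty flat. By Lemma \ref{extend}(2) and descending induction on $F$, the two systems are isomorphic on $L(M)\sm\{\emptyset\}$. The sum is Hodge at $\emptyset$, so it satisfies (HR) there, again by Lemma \ref{extend}(2).
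\end{proof}

\subsection{Deletion and contraction}\label{sec:deletion}
\begin{proof}[Proof of Theorem \ref{exists}]
We use induction on $|\cI|$. By Lemma \ref{split}, we may assume the following.
\begin{itemize}
\item[$(*)$] For any matroid with fewer elements than $M$, every Hodge system on the nonempty flats satisfies (HR) at $\emptyset$.
\end{itemize}
Since only $L(M)$ matters, we may take $M$ to be simple. By Example \ref{boolean}, we may assume that some element $e$ is not a coloop.

Start with $N_\cI=\Q$, where $W^\cI_k$ is $\Q$ for $k\geq0$ and zero otherwise. Working downward, apply $(*)$ to $M^F$ and then Lemma \ref{extend}(3), for each flat $F\neq\emptyset,\cI$. This yields a Hodge system $N$ on $L(M)\sm\{\emptyset\}$ with $T_F=0$ for $F\neq\cI$. By Lemma \ref{extend}(3), it remains only to prove (HR) at $\emptyset$.

\medskip\noindent{\em Step 1: Push forward to the deletion.}
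Let $M'=M\sm e$, and let $\pi:L(M)\to L(M')$ be the map $G\mapsto G\sm e$. For a flat $F$ of $M'$, let $\bar F$ be its closure in $M$. Then $\pi(G)\geq F$ if and only if $G\geq\bar F$. The flats $F$ and $\bar F$ have the same corank, because $e$ is not a coloop. For $F\neq\emptyset$, put
$$N'_F:=\bigoplus_{\pi(G)=F}N_G\qquad\text{and}\qquad W'^F_k:=W^{\bar F}_k.$$
Axiom (S1) is inherited from $N$. Lemma \ref{basic}(1) gives $W'_k(U)=W_k(\pi^{-1}U)$ for every upper set $U$, and then (S2). Thus $N'$ is a system on $L(M')\sm\{\emptyset\}$. We use primes for everything attached to it.

\medskip\noindent{\em Step 2: The system $N'$ is Hodge.}
We check this at $F$, assuming it above $F$. If $\pi^{-1}(F)=\{\bar F\}$, there is nothing to prove. Otherwise $\pi^{-1}(F)=\{F,G\}$, where $G=F\cup e$ covers $F$, and $G\neq\cI$ because $e$ is not a coloop. By Lemma \ref{basic}(3), $W^F_k\cap N_{>F}$ is the sum of the spaces $W^K_{k-\rk K+\rk F}$ for $K>F$. Only the term $K=G$ has a component in $N_G$, so we have exact sequences
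\begin{equation}\label{ses}
0\to S^G_{k-1}\to S'^F_k\to S^F_k\to0.
\end{equation}
Since $T_F=T_G=0$, it follows that $S'^F_{\lfloor n/2\rfloor}=N'_F$. By Lemma \ref{basic}(3), this says that $W'^F_m\cap N'_F=0$. Now $(*)$, applied to $(M')^F$, and Lemma \ref{extend}(1) show that $N'$ is Hodge at $F$ in degrees $k\leq m$.

The only other degree to consider is $n/2$, when $n$ is even. The system $N$ is Hodge at $F$ and $G$, so \eqref{signature} and \eqref{ses} show that $N'_F=N_F\oplus N_G$ has signature
$$\sum_k(-1)^{n+k}\Big(\dim S^F_k/S^F_{k-1}+\dim S^G_{k-1}/S^G_{k-2}\Big)=\sum_k(-1)^{n+k}\dim S'^F_k/S'^F_{k-1}.$$
The terms with $k\leq m$ add up to the signature of $S'^F_m$. Its orthogonal complement therefore has signature $(-1)^{n+n/2}$ times its dimension, so it is definite of the required sign.

\medskip\noindent{\em Step 3: Add the two inequalities.}
We now work at the flat $\emptyset$, so $n=\rk M$. Since $\pi^{-1}(\emptyset)=\{\emptyset,e\}$, we have $N_{>\emptyset}=N_e\oplus N'_{>\emptyset}$. Writing $a=(a_e,a')$, we obtain the deletion-contraction identity
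\begin{equation}\label{delcon}
\form ab=\form{a_e}{b_e}+\form{a'}{b'}.
\end{equation}
By Lemma \ref{basic}(1), $A_k$ projects onto both $S^e_k$ and $A'_k$. By definition, $B_k$ contains both $W^e_{k-1}$ and $B'_k$. By Step 2 and $(*)$, the system $N'$ satisfies (HR) at $\emptyset$.

Let $k\leq m$ and $a\in A_k\cap A_{k-1}^\perp$. Since $B_k\subset A_k\cap A_k^\perp$, we are free to change $a$ by an element of $W^e_{k-1}\subset B_k$. As $S^e_{k-1}$ is nondegenerate, we may use this freedom to arrange that $a_e\perp S^e_{k-1}$. Then \eqref{delcon} shows that $a'\perp A'_{k-1}$ as well. Hence both terms on the right-hand side of
$$(-1)^{n+k-1}\form aa=(-1)^{n+k-1}\form{a_e}{a_e}+(-1)^{n+k-1}\form{a'}{a'}$$
are non-negative: the first because $N$ is Hodge at the flat $e$ of corank $n-1$, and the second by (HR) for $N'$. If both vanish, then $a_e=0$ and $a'\in B'_k$, so $a\in B_k$. This proves (HR).
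\end{proof}

\begin{remark}
In a minimal system, $W^\emptyset_0$ is spanned by a vector whose component at $F$ pairs with itself to give $\mu(F,\cI)$. In degree zero, Step 3 is thus the familiar deletion-contraction proof that the M\"obius function of a geometric lattice alternates in sign.
\end{remark}

\subsection{Kazhdan-Lusztig polynomials}\label{sec:KL}
\begin{proof}[Proof of Theorem \ref{comb}]
Uniqueness holds by induction on rank, because \eqref{recursion} determines $t^{\rk M}P_M(t^{-1})-P_M(t)$, and the degree bound then determines $P_M(t)$.

Choose a minimal system for $M$, and put
$$P_F(t):=\sum_k\dim(S^F_k/S^F_{k-1})\,t^k,\qquad Z_F(t):=\sum_k\dim(W^F_k/W^F_{k-1})\,t^k.$$
By \eqref{formulas} and descending induction, $W^F_k=0$ for $k<0$, so these are polynomials. Minimality gives $P_\cI(t)=1$ and $\deg P_F(t)<\frac12\crk F$ for $F\neq\cI$. Items 1 and 3 of Lemma \ref{basic} give
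$$\dim W^F_k=\sum_{G\geq F}\dim\,(S^G_{\crk G-1-k})^\perp,\qquad\text{that is,}\qquad Z_F(t)=\sum_{G\geq F}t^{\crk G}P_G(t^{-1}).$$
Axiom (S1) gives $Z_F(t)=t^{\crk F}Z_F(t^{-1})$, which is the symmetry of the $Z$-polynomial of \cite{PXY}. Therefore
$$\sum_{G\geq F}t^{\crk G}P_G(t^{-1})=\sum_{G\geq F}t^{\rk G-\rk F}P_G(t).$$
Multiplying by $\mu(\emptyset,F)$ and summing over $F$, we get $t^{\rk M}P_\emptyset(t^{-1})=\sum_G\chi_{M_G}(t)P_G(t)$. The restriction of our system to $[G,\cI]$ is a minimal system for $M^G$, so by induction $P_G(t)=P_{M^G}(t)$ for $G\neq\emptyset$. Thus $P_M(t):=P_\emptyset(t)$ has all of the required properties, and its coefficients are dimensions.
\end{proof}

\section{Geometry}\label{sec:geometry}
This section shows that, for $M=M_\cA$, a minimal system computes the equivariant intersection cohomology of a compactification of $X_\cA$. The comparison follows the general pattern described in \cite[\S4]{BP}, except that vanishing in odd degrees is now an output rather than an input.

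\subsection{The compactification}
Let $d=\dim V$, and let $Y=Y_\cA$ be the closure of $V$ in $(\bP^1)^\cI$, as in \cite{AB,PXY}. Scaling gives an action of $\Gm$ on $Y$. Scaling a general vector to infinity shows that $Y$ contains $p:=(\infty,\ldots,\infty)$. Inverting the coordinates identifies $X_\cA$ with the open subset of $Y$ on which no coordinate is zero, and it takes the cone point to $p$.

For a flat $F$, let $V_F$ and $V^F$ be the image and kernel of the projection $V\to\bA^F$. The subspace $V^F\subset\bA^{\cI\sm F}$ is an arrangement $\cA^F$ with matroid $M^F$. Let $Y_F\subset Y$ be the locus where the finite coordinates are exactly those in $F$, and put $Y_U:=\bigcup_{F\in U}Y_F$. The next lemma is known \cite{PXY,KLS}; we include its proof.

\begin{lemma}\label{product}
The sets $Y_F$ partition $Y$. Each $Y_{\geq F}$ is open, and there is a $\Gm$-equivariant isomorphism $Y_{\geq F}\cong V_F\times Y_{\cA^F}$ over $\Fq$ that respects the partitions. In particular, $Y_F\cong V_F$.
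\end{lemma}

\begin{proof}
If a coordinate on $V$ is a linear combination of some others, then it is finite at every point of $Y$ where those are finite. So the finite coordinates of any point form a flat. The set $Y_{\geq F}$ is the open locus where the coordinates in $F$ are finite, and it is the closure of $V$ in $V_F\times(\bP^1)^{\cI\sm F}$. Choose a linear splitting $\sigma:V_F\to V$. The automorphism $(v,z)\mapsto(v,z-\sigma(v)_{\cI\sm F})$ of this product takes $V$ to $V_F\times V^F$.
\end{proof}

The fixed points of $\Gm$ are the origins $p_F\in Y_F$, and the action is free elsewhere.

\subsection{Intersection cohomology}
Cohomology is taken over $\overline{\mathbb F}_q$ with coefficients in $\Ql$. The complex $\IC=\IC_Y$ is normalized to be the constant sheaf in degree zero on $V$. A graded vector space is {\bf even} if it vanishes in odd degrees. Besides the usual exact sequences and the K\"unneth formula, we use the following standard facts.

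\begin{itemize}
\item[(G1)] If $d>0$, then $\HH^i(\IC_p)=0$ for $i\geq d$, and $\HH^i_{\{p\}}(Y;\IC)=0$ for $i\leq d$. Intersection complexes commute with smooth pullback. For open $O\subset Y$, the groups $\IH^i(O)$ and $\IH_c^{2d-i}(O)$ are dual \cite{BBD}.
\item[(G2)] Since $\Gm$ contracts $X_\cA$ to $p$, restriction $\IH^*(X_\cA)\to\HH^*(\IC_p)$ is an isomorphism \cite[Corollary 1]{Springer}.
\item[(G3)] For a $\Gm$-equivariant complex $K$ on a variety $Z$, there is a spectral sequence from $\Ql[h]\otimes\HH^*(Z;K)$ to $\HH^*_{\Gm}(Z;K)$, where $\deg h=2$. In particular, if $\HH^*(Z;K)$ is even, then $\HH^*_{\Gm}(Z;K)$ is even and free over $\Ql[h]$, and its quotient by $h$ is $\HH^*(Z;K)$. Restriction to the fixed locus becomes an isomorphism after inverting $h$, because $h$ is nilpotent on the complement of that locus. See \cite{BL,Achar}.
\end{itemize}
Fact (G3) also covers compact supports on open subsets of $Y$, by extending $\IC$ by zero.

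\begin{remark}
These facts do not contain the difficulty. For odd $q$, they remain true with coefficients in $\mathbb F_2$, where odd vanishing fails: for three pairwise independent vectors in a plane, $X_\cA$ is a quadric cone and $\IH^1(X_\cA;\mathbb F_2)\neq0$.
\end{remark}

\subsection{The comparison}
Fix a minimal system $N$ for $M$, and extend its scalars to $\Ql$. Every cohomology group of degree $2k$ will be given the Tate twist $(k)$, so that multiplication by $h$ commutes with Frobenius. Put
$$\tilde N_F:=\varinjlim_k\HH^{2k}_{\Gm}(\IC_{p_F}),$$
with transition maps given by $h$. For an upper set $U$, restriction to the fixed points maps $\IH^{2k}_{\Gm}(Y_U)$ and $\IH^{2k}_{\Gm,c}(Y_U)$ to $\tilde N_U:=\bigoplus_{F\in U}\tilde N_F$. Let $\tilde W^F_k\subset\tilde N_{\geq F}$ be the image of $\IH^{2k}_{\Gm}(Y_{\geq F})$.

\begin{proposition}\label{compare}
Each stalk $\HH^*(\IC_{p_F})$ is even, Frobenius acts trivially on each $\tilde N_F$, and there are isomorphisms $\tilde N_F\cong N_F$ that take $\tilde W^F_k$ to $W^F_k$ for all $F$ and $k$.
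\end{proposition}

\begin{proof}
We use descending induction on $F$, the case $F=\cI$ being clear. Lemma \ref{product} lets us replace $\cA$ by $\cA^F$. We may thus assume that $F=\emptyset$, that $n=d>0$, and that the identifications have been made for all nonempty flats. Let $Y^\circ=Y\sm\{p\}$. By (G1) and (G3), restriction from $Y$ to $Y^\circ$ is an isomorphism on $\IH^i$ and on $\IH^i_{\Gm}$ for $i<d$.

\medskip\noindent{\em Step 1: The cohomology of $Y^\circ$.}
Let $U$ be an upper set of nonempty flats. By Lemma \ref{product}, each $Y_G$ is an affine space on which $\IC$ is pulled back from $p_G$. Hence $\IH^*_c(Y_U)$ is even, and by duality so is $\IH^*(Y_U)$. By (G3), the equivariant groups are even, and in each degree they embed in $N_U$. Their Mayer-Vietoris sequences therefore break into short exact sequences. By induction on $|U|$, it follows that
$$\IH^{2k}_{\Gm}(Y_U)=W_k(U)\qquad\text{and}\qquad\IH^{2k}_{\Gm,c}(Y_U)=\sum_{G\in U}\IH^{2k}_{\Gm,c}(Y_{\geq G}).$$
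Now $Y_{\geq G}$ is the product of a projective variety with $V_G$, whose Euler class is $\pm h^{\rk G}$. The Thom isomorphism thus gives $\IH^{2k}_{\Gm,c}(Y_{\geq G})=W^G_{k-\rk G}$. We conclude that
$$\IH^{2k}_{\Gm}(Y^\circ)=A_k\qquad\text{and}\qquad\IH^{2k}_{\Gm,c}(Y^\circ)=B_k.$$

\noindent{\em Step 2: The stalk at $p$ is even.}
Let $2k\leq d$. Reducing modulo $h$ identifies $\IH^{2k}_c(Y^\circ)\to\IH^{2k}(Y^\circ)$ with $B_k/B_{k-1}\to A_k/A_{k-1}$. This map is injective, because $B_k=A_{d-1-k}^\perp\subset A_{k-1}^\perp$ and $A_{k-1}\cap A_{k-1}^\perp=B_{k-1}$ by \eqref{radical}. It factors through $\IH^{2k}(Y)$, so the last map in the exact sequence
$$\IH^{2k-1}(Y)\to\HH^{2k-1}(\IC_p)\to\IH^{2k}_c(Y^\circ)\to\IH^{2k}(Y)$$
is injective. The first group equals $\IH^{2k-1}(Y^\circ)=0$. Hence $\HH^{2k-1}(\IC_p)=0$, and (G1) takes care of the higher odd degrees.

\medskip\noindent{\em Step 3: The identification at $p$.}
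We now know that $\IH^*(Y)$ is even, so $\IH^{2k}_{\Gm}(Y)=\tilde W^\emptyset_k$. By (G3), the spaces $\tilde S_k:=\HH^{2k}_{\Gm}(\IC_p)$ filter $\tilde N_\emptyset$ with successive quotients $\HH^{2k}(\IC_p)$, and $\tilde S_m=\tilde N_\emptyset$ by (G1). The equivariant long exact sequence of the pair $(Y,p)$ breaks into short exact sequences
$$0\to B_k\to\tilde W^\emptyset_k\to\tilde S_k\to0.$$
For $k\leq m$, the restriction $\tilde W^\emptyset_k\to A_k$ is an isomorphism. Taking $k=m$, we obtain $\tilde N_\emptyset\cong A_m/B_m=N_\emptyset$. Frobenius acts trivially on this space, since it acts trivially on $A_m\subset\tilde N_{>\emptyset}$. For $k\leq m$, we get $\tilde W^\emptyset_k=\{(\bar a,a)\mid a\in A_k\}$, which is $W^\emptyset_k$ by \eqref{formulas}. For $k>m$, both $\tilde W^\emptyset_k$ and $W^\emptyset_k$ meet $N_{>\emptyset}$ in $B_k$, and both contain $W^\emptyset_m$, which projects onto $N_\emptyset$. So both are equal to $W^\emptyset_m+B_k$.
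\end{proof}

\begin{proof}[Proof of Theorem \ref{geom}]
By (G2) and Proposition \ref{compare}, $\IH^*(X_\cA)$ is even, and
$$\IH^{2k}(X_\cA)(k)\cong\tilde S_k/\tilde S_{k-1}\cong S^\emptyset_k/S^\emptyset_{k-1}$$
with trivial Frobenius action. Removing the twist, we find that Frobenius acts on $\IH^{2k}(X_\cA)$ as $q^k$. By Subsection \ref{sec:KL}, the dimension of this space is the coefficient of $t^k$ in $P_{M_\cA}(t)$.
\end{proof}

\begin{remark}
Finiteness of the field was used only to speak of Frobenius. The same proof works for complex arrangements and topological intersection cohomology, which recovers \cite[Proposition 3.12]{EPW} with no reduction to positive characteristic.
\end{remark}

\end{document}
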